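# Earth mover's distance over a doubling space can be universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1986 Bourgain proved that the Wasserstein space over $\ell_1$ contains every finite metric space with bounded distortion, and asked what happens over the plane. We show that universality occurs over finite-dimensional spaces. It holds over every Carnot group whose commutator subgroup has dimension at least two, over the corresponding discrete nilpotent groups, and over Laakso spaces of dimension arbitrarily close to one. We also show that the largest cotype 2 constant of a transportation cost space over a doubling space of aspect ratio $\Delta$ is $(\log\log\Delta)^{1/2-o(1)}$. The upper bound applies to the planar grid. Bourgain's question for $\mathbb R^d$ itself is not settled here.

## 1. Introduction

For a metric space $X$, let $P_1(X)$ be the finitely supported probability measures with the earth mover's distance. Let $\mathrm{TC}(X)$ be the transportation cost space, also called the Lipschitz-free space. Its dual is the space of Lipschitz functions modulo constants.

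Call $P_1(X)$ *universal* if every finite metric space embeds in it, after rescaling, with distortion arbitrarily close to $1$. Let $C_q(X)$ be the cotype $q$ constant of $\mathrm{TC}(X)$, that is, the least $C$ such that
$$\Big(\sum_i\|\mu_i\|^q\Big)^{1/q}\le C\,\mathbb E\Big\|\sum_i\varepsilon_i\mu_i\Big\|$$
for all finite families $(\mu_i)$, where the $\varepsilon_i$ are independent random signs. Universality is equivalent to $C_q(X)=\infty$ for all finite $q$; see [ANN].

### Previous results

Naor and Schechtman [NS] proved that $P_1(\mathbb R^2)$ does not embed in $L_1$. Gartland and Ostrovskii [GO] found the sharp logarithmic $L_1$-distortion over planar grids, diamond graphs and Laakso graphs. Grids of all dimensions are treated in [GORY].

Universality is a much stronger obstruction: it excludes bi-Lipschitz embeddings into every Banach space of finite cotype. Bourgain [B] proved it for $X=\ell_1$ and raised the question for the plane. It holds over every infinite-dimensional Banach space; see [GG]. Andoni, Naor and Neiman [ANN] embedded all finite $1/p$-snowflakes in the Wasserstein $p$-space over $\mathbb R^3$ for $p>1$, but their construction degenerates as $p\to1$. To my knowledge, no doubling space with universal $P_1(X)$ was known.

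Recent results go in the opposite direction. Dilworth, Kutzarova, Ostrovskii and Speckhofer [DKOS] proved cotype 2 over diamond graphs. Cheng and Liu [CL] proved finite cotype over every snowflaked space. For the $n\times n$ grid, the best bound I know of is $C_2=O(\log n)$, which comes from the embedding into $L_1$.

### New results

**Theorem A.** *In each of the following cases, $P_1(X)$ is universal and $\mathrm{TC}(X)$ contains every $\ell_\infty^n$ almost isometrically.*

1. *$X$ is a Carnot group $G$ with $\dim[G,G]\ge2$, with a Carnot–Carathéodory metric.*
2. *$X$ is a finitely generated nilpotent group whose commutator subgroup is not virtually cyclic, with a word metric.*
3. *$X$ is one of the Laakso spaces $L_\infty$ defined in Section 3.*

All these spaces are doubling. Examples are the Engel group, which is homeomorphic to $\mathbb R^4$, and the group of $4\times4$ unitriangular integer matrices. The spaces in (3) are compact, have dimension as close to $1$ as we wish, and embed bi-Lipschitzly in $L_1$ [La, CK]. The only Carnot groups not covered are Euclidean spaces, Heisenberg groups, and products of one of each.

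**Theorem B.** *If a finite metric space $X$ has doubling constant $D\ge2$ and aspect ratio $\Delta$, then*
$$C_2(X)\le C\sqrt{\log D+\log\log 4\Delta},$$
*with $C$ absolute. In particular, $C_2=O(\sqrt{\log\log n})$ for the $n\times n$ grid. Conversely, for all large $\Delta$ there is a space with doubling constant $O(1)$, aspect ratio at most $\Delta$, and*
$$C_2(X)\ge c\sqrt{\frac{\log\log\Delta}{\log\log\log\Delta}}.$$

The Laakso *graphs* of [GO] are series-parallel, and they behave differently from the Laakso *spaces*.

**Theorem C.** *There is an absolute bound on $C_2(X)$ over all finite connected graphs $X$ of treewidth at most two, with arbitrary positive edge lengths.*

This extends the diamond graph result of [DKOS].

### Idea of the proof of Theorem A

Finite cotype lets one lift Lipschitz maps through a certain linear quotient with a small constant. We start from a high-dimensional graph on which no such lift exists. Each vertex is represented by a nearly straight curve in $X$, and each edge by a moment when two of these curves come close. Only one pair meets at a time, so low dimension is no obstacle.

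If all the meetings take place in a short interval, every lift must oscillate quickly along one of the curves. Repeating this at smaller scales accumulates more energy than a Lipschitz map can have.

Accumulating energy through strict convexity goes back to [LP, NR]. In Carnot groups we use the low cost of moving in commutator directions, which also underlies the Markov convexity estimates of [Li, G]. Lemma 2 is a finite version of the principle that Lipschitz sections can be linearized [GK].

## 2. Lifts and a test graph

Let $\Omega=\{-1,1\}^n$ with the uniform probability. Put $Y=\mathbb R^\Omega$ and $Z=\mathbb R^n$. On both spaces, $\|\cdot\|$ is the supremum norm and $|\cdot|$ is the unnormalized Euclidean norm. Lipschitz constants refer to $\|\cdot\|$ unless stated otherwise. Define the surjection
$$Q:Y\to Z,\qquad Qy=\mathbb E[\,y(\varepsilon)\,\varepsilon\,].$$
A *lift* of $f:X\to Z$ is a map $F:X\to Y$ with $QF=f$.

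Let $\lambda_n(X)$ be the least $\lambda$ such that
$$\sum_{i=1}^n\|\mu_i\|\le\lambda\,\mathbb E\Big\|\sum_{i=1}^n\varepsilon_i\mu_i\Big\|\qquad(\mu_i\in \mathrm{TC}(X)).$$
It is the supremum of its values on finite subsets of $X$. A bijection of distortion $A$ changes it by a factor of at most $A$. Hölder's inequality gives
$$\lambda_n(X)\le C_q(X)\,n^{1-1/q}.\tag{1}$$

To prove Theorem A, it suffices to show that
$$\lambda_n(X)\ge c_X\,n\qquad(n\ge6).\tag{2}$$
Indeed, (1) and (2) exclude finite cotype. By the Maurey–Pisier theorem [MP], $\mathrm{TC}(X)$ then contains every $\ell_\infty^k$ almost isometrically. So any finite metric space embeds almost isometrically as a family of finitely supported measures $\mu_x$ of mass zero. Choose a finitely supported positive measure $\nu$ dominating all $|\mu_x|$. Then $x\mapsto(\nu+\mu_x)/\nu(X)$ is the required embedding in $P_1(X)$.

**Lemma 1.** *$\lambda_n(X)$ is the least $\lambda$ such that every Lipschitz $f:X\to Z$ has a lift with $\operatorname{Lip}F\le\lambda\operatorname{Lip}f$.*

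*Proof.* Consider the functional $\sum\varepsilon_i\mu_i\mapsto\sum\langle\mu_i,f_i\rangle$ on a subspace of $L_1(\Omega;\mathrm{TC}(X))$. Its norm is at most $\lambda_n(X)\operatorname{Lip}f$. A Hahn–Banach extension is a family $(F_\varepsilon)$ of functions with this Lipschitz bound, such that $QF-f$ is constant. Subtract a lift of that constant.

Conversely, every lift satisfies
$$\sum_i\langle\mu_i,f_i\rangle=\mathbb E\Big\langle\sum_i\varepsilon_i\mu_i,F_\varepsilon\Big\rangle\le\operatorname{Lip}(F)\,\mathbb E\Big\|\sum_i\varepsilon_i\mu_i\Big\|.\tag{3}$$
Take each $f_i$ to be a 1-Lipschitz function norming $\mu_i$. ∎

Put $R=n^3$. Let $V$ be the set of $v\in\mathbb Z^n$ with $\|v\|\le R$ whose coordinates all have the same parity. Join $v$ and $w$ by an edge if $v-w\in\Omega$. Every edge joins an *even* vertex to an *odd* one. Write $N$ for the number of vertices, so that $\log N=O(n\log n)$.

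**Lemma 2.** *If $y:V\to Y$ satisfies $Qy(v)=v$ for all $v$, then $\|y(v)-y(w)\|\ge2n/3$ for some edge $vw$.*

*Proof.* Let $\Lambda$ be the maximum over edges. We may assume $y(0)=0$. Let $S=\varepsilon^1+\dots+\varepsilon^R$ be a sum of independent uniform elements of $\Omega$. Then $\|y(S)\|\le R\Lambda$.

Both $S$ and $S'=S-2\varepsilon^1$ are adjacent to $S-\varepsilon^1$. Also $(S',-\varepsilon^1)$ has the same law as $(S,\varepsilon^1)$. Hence
$$2\Lambda\ge\mathbb E\big[y(S)(\varepsilon^1)-y(S')(\varepsilon^1)\big]=\mathbb E\big[y(S)(\varepsilon^1)-y(S)(-\varepsilon^1)\big].$$
Given $S$, the vector $\varepsilon^1$ has density $\prod_i(1+\varepsilon_iS_i/R)$ on $\Omega$. So the right side equals
$$2\,\mathbb E_S\mathbb E_\varepsilon\Big[y(S)(\varepsilon)\sum_{|A|\text{ odd}}\ \prod_{i\in A}\frac{\varepsilon_iS_i}{R}\Big].$$
The singletons $A$ contribute $2\,\mathbb E|S|^2/R=2n$. By Cauchy–Schwarz and orthogonality, the other terms contribute at most
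$$2R\Lambda\Big(\sum_{k\ge3}\binom nk R^{-k}\Big)^{1/2}\le R\Lambda\,(n/R)^{3/2}=\Lambda$$
in absolute value. Thus $3\Lambda\ge2n$. ∎

**Lemma 3.** *Let $n\ge6$ and $s>0$, and let $J\subset[0,1]$ be an interval. Let $u_v:[0,1]\to Y$, for $v\in V$, be Lipschitz maps with $Qu_v=sv$ on $J$. Suppose that for every edge $vw$ there is $t\in J$ with $\|u_v(t)-u_w(t)\|\le ns/3$. Then*
$$\frac1N\sum_v\int_0^1|u_v'|^2\ge\frac{s^2}{N|J|}.$$

*Proof.* Fix $t_0\in J$. By Lemma 2, some edge has $\|u_v(t_0)-u_w(t_0)\|\ge2ns/3$. So one of $u_v,u_w$ moves by at least $ns/6\ge s$ within $J$. Apply Cauchy–Schwarz. ∎

In Sections 3 and 4, we fix $n\ge6$ and put
$$B=2^nn^2,\qquad \ell=\frac1{100\,NBnR^2}.$$
Let $\chi$ be the continuous function that vanishes outside $[\frac18,\frac78]$, equals $1$ on $[\frac38,\frac58]$, and has slope $\pm4$ in between.

We use McShane's theorem coordinatewise: a map from a subset of a metric space into $Z$ extends with the same Lipschitz constant and the same supremum norm.

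## 3. Laakso spaces

Fix an integer $m\ge3$, and put $W_j=m^{-j}\mathbb Z\setminus m^{-j+1}\mathbb Z$. Form $L_k$ from $[0,1]\times\{0,1\}^k$ by identifying $(t,\omega)$ with $(t,\omega')$ whenever $t\in W_j$ and the words $\omega,\omega'$ differ only in digit $j$. With the path metric, $L_k$ is a graph with edges of length $m^{-k}$. We call $t$ the *height*.

Appending a zero embeds $L_k$ isometrically in $L_{k+1}$. The completion of the union is the Laakso space $L_\infty$. It is Ahlfors regular of dimension $1+\log2/\log m$ [La, CK].

We need three elementary facts.

- **(L1)** If $\omega,\omega'$ differ in two digits $j<j'$, then $d((t,\omega),(t',\omega'))\ge m^{-j'}$. Indeed, a connecting path must visit heights in both $W_j$ and $W_{j'}$.
- **(L2)** Each interval $[im^{-j},(i+1)m^{-j}]$ meets every $W_{j'}$ with $j'>j$. So a path parametrized by height can change any chosen digits beyond the $j$th while crossing it. Likewise, $d((t,\omega),(t,\omega'))\le2m^{-j}$ if the first $j$ digits agree.
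- **(L3)** The part of $L_{M+k}$ over each edge of $L_M$ is a copy of the graph $L_k$ scaled by $m^{-M}$. Different copies meet only at their extreme heights.

### The curves

Choose the least $p$ such that $\tau=m^{-p}$ satisfies $4\tau N^2\le\ell$. Put $q=p+2+2\lceil\log_2N\rceil$. Choose the least $M\ge q+2$ with $m^{M-q}\ge2R$, and put $s=m^{-M}$. Then $M=O(n\log n)$.

Assign to each $v\in V$ a *resting word* of length $M$ with three fields:

- The *flag*, in digits $p+1$ and $p+2$, is $00$.
- The *name*, in digits $p+3,\dots,q$, is a binary code for $v$ with each digit written twice.
- The *parity*, in digits $M-1$ and $M$, is $00$ for even $v$ and $11$ for odd $v$.

All other digits are zero.

Choose an interval $J\subset[\frac38,\frac58]$ with endpoints in $\tau\mathbb Z$, made of one *slot* of length $4\tau$ for each edge of the test graph. Thus $|J|\le\ell$.

Using (L2), define paths $\gamma_v$ in $L_M$ from $(0,\mathbf 0)$ to $(1,\mathbf 0)$, parametrized by height. During $[0,\tau]$ the path moves to its resting word, and during $[1-\tau,1]$ it returns to $\mathbf 0$. In the slot of the edge $vw$, both $\gamma_v$ and $\gamma_w$ take four steps, each of duration $\tau$:

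1. Set the flag to $11$.
2. Set the name to zero.
3. Restore the name.
4. Reset the flag to $00$.

At all other times the paths rest. At the middle of the slot, the two words differ only in parity. Hence at that time
$$d(\gamma_v(t),\gamma_w(t))\le2m^2s.\tag{4}$$

We claim that
$$d(\gamma_v(t),\gamma_w(t'))\ge s\|v-w\|\qquad(t,t'\in[\tau,1-\tau]).\tag{5}$$
For adjacent $v,w$, apply (L1) to the parity. For distinct nonadjacent $v,w$, it suffices to get the lower bound $m^{-q}\ge2Rs$. This is clear if $|t-t'|\ge\tau$, and it follows from (L1) if both names are intact. In the remaining case, one path, say $\gamma_v$, is in step 2 or 3 of a slot, and $t'$ lies in the same slot. Since $w$ is not adjacent to $v$, the path $\gamma_w$ is resting. The flags are $11$ and $00$, so (L1) applies again.

By (5), there is a 1-Lipschitz map $g^0:L_M\to Z$ with $\|g^0\|\le sR$ that equals $sv$ on $\gamma_v([\tau,1-\tau])$. Let $g$ equal $\chi(t)g^0$ at the vertices and be affine on the edges. Then:

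- $\operatorname{Lip}g\le1+4sR\le2$, and $g$ vanishes at heights $0$ and $1$.
- $g\circ\gamma_v=sv$ on $J$.
- $|(g\circ\gamma_v)'|^2\le16nR^2s^2$.

### The iteration

Put $\lambda=n/(6m^2)$.

**Proposition 4.** *Suppose $k\ge0$, $ks^2\le2B$ and $\|z\|\le3$. There is a 3-Lipschitz map $f:L_{kM}\to Z$, affine on edges, equal to $0$ at height $0$ and to $z$ at height $1$, with the following property. For every $\lambda$-Lipschitz lift $F$, the vector $a=F(1,\mathbf 0)-F(0,\mathbf 0)$ satisfies*
$$|a|^2+ks^2\le B+4B|z|^2.$$

*Proof.* We always have $|a|^2\le2^n\lambda^2\le B$. So $f=tz$ works if $k=0$ or $|z|\ge1$.

Otherwise, the map $tz+g$ on $L_M$ has a slope $z_e$ on each edge $e$, with $\|z_e\|\le3$. On the copy of $L_{(k-1)M}$ over $e$, use the map given by induction for $z_e$. Scale it by $s$ and translate it to match $tz+g$ at the ends of $e$. By (L3), these maps glue to a 3-Lipschitz map $f$.

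Let $F$ be a $\lambda$-Lipschitz lift, and let $a_e$ be its difference quotient across $e\subset L_M\subset L_{kM}$. By induction,
$$|a_e|^2+(k-1)s^2\le B+4B|z_e|^2.\tag{6}$$

Define $u_v(t)=F(\gamma_v(t))-F(0,\mathbf 0)-ta$ for $t\in s\mathbb Z\cap[0,1]$, and interpolate linearly. Then $u_v(0)=u_v(1)=0$ and $Qu_v=g\circ\gamma_v$. By (4) and the choice of $\lambda$, Lemma 3 applies.

Along $\gamma_v$, the mean of $|a_e|^2$ is $|a|^2+\int|u_v'|^2$. The mean of $|z_e|^2$ is at most $|z|^2+16nR^2s^2$. Average (6) along each $\gamma_v$ and then over $v$:
$$|a|^2+\frac{s^2}{N\ell}+(k-1)s^2\le B+4B|z|^2+64BnR^2s^2.$$
Since $1/(N\ell)=100BnR^2$, the induction is complete. ∎

Take $z=0$ and $B<ks^2\le2B$. The conclusion is then impossible, so $f$ has no $\lambda$-Lipschitz lift. By Lemma 1,
$$\lambda_n(L_{kM})\ge\frac n{18m^2}.\tag{7}$$
This proves Theorem A(3).

Since $f$ is affine on edges, (7) also holds for the vertex set of $L_{kM}$. Fix $m=3$. Then $\log(kM)=O(n\log n)$. So for large $K$, the vertex set of $L_K$ satisfies (7) with $n\asymp\log K/\log\log K$. These vertex sets are uniformly doubling and have aspect ratio at most $3^{K+1}$. Together with (1), this proves the lower bound in Theorem B.

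## 4. Nilpotent groups

### 4.1 Two model groups

Let $(r,e)$ be $(2,1)$ or $(1,2)$. Put $G=\mathbb R\times(\mathbb R^e)^{r+1}$, with coordinates $(t,x_0,\dots,x_r)$. A curve is *horizontal* if $dx_i=x_{i+1}\,dt$ for all $i<r$. Its length is $\int(dt^2+|dx_r|^2)^{1/2}$, and $d$ is the resulting geodesic metric.

These are the standard jet models of two Carnot groups:

- For $(r,e)=(2,1)$, the Engel group, with nonzero brackets $[\mathsf x,\mathsf y]=\mathsf z$ and $[\mathsf x,\mathsf z]=\mathsf w$.
- For $(r,e)=(1,2)$, the five-dimensional group with nonzero brackets $[\mathsf x,\mathsf y_i]=\mathsf z_i$, $i=1,2$.

For a smooth $\mathbb R^e$-valued function $\psi$, put $j\psi=(\psi,\psi',\dots,\psi^{(r)})$. The curve $\gamma_\psi(t)=(t,j\psi(t))$ is horizontal, with speed $(1+|\psi^{(r+1)}|^2)^{1/2}$.

Translations in $t$ are isometries. So is adding the jet of a polynomial of degree at most $r$. Using also the dilations, we get a constant $C_0\ge1$ such that
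$$C_0^{-1}\rho(x-x')\le d((t,x),(t,x'))\le C_0\,\rho(x-x'),\qquad \rho(x)=\max_i|x_i|^{1/(r+1-i)}.\tag{8}$$

Fix an interval $J\subset[\frac38,\frac58]$ of length $\ell$. The next lemma arranges meetings at distance $s$ while changing the direction of each curve by only $O(s^2)$.

**Lemma 5.** *There is $C_*=C_*(n)$ such that, for all small $s>0$, there are smooth maps $\varphi_v:[0,1]\to\mathbb R^e$, $v\in V$, with these properties.*

- **(a)** *$j\varphi_v$ vanishes at $0$ and $1$, and $|\varphi_v^{(r+1)}|\le C_*s^2$.*
- **(b)** *For $v\ne w$, we have $j\varphi_v\ne j\varphi_w$ everywhere on $(0,1)$, and $\rho(j\varphi_v-j\varphi_w)\ge s\|v-w\|$ on $[\frac18,\frac78]$.*
- **(c)** *Each edge $vw$ has a meeting time in $J$ at which $\rho(j\varphi_v-j\varphi_w)=s$.*

*Proof.* Divide $J$ into one slot for each edge. We first define smooth real functions $h_v$. For even vertices, they are distinct negative constants. For odd vertices, they rest at distinct positive constants. In the slot of an edge $vw$ with $v$ odd, $h_v$ descends with negative derivative to the level $h_w$, and then returns with positive derivative. All other functions are constant in that slot.

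Every zero of a difference $h_v-h_w$ is therefore simple, except for one tangency for each edge. Near the tangency, $h_v-h_w\ge0$, where $v$ is the odd vertex. Outside fixed small neighbourhoods of its tangencies, every pair satisfies
$$\max(|h_v-h_w|,\ |h_v'-h_w'|)\ge\kappa$$
for some $\kappa>0$.

Put $\eta=(4R^2+1)s^2/\kappa$. Let $\pi_v$ be $1$ for odd $v$ and $0$ for even $v$. Let $\beta$ be smooth, flat and zero at $0$ and $1$, positive on $(0,1)$, and equal to $1$ on $[\frac18,\frac78]$. Define
$$\varphi_v=\beta\cdot(\eta h_v+s^3\pi_v)\quad(r=2),\qquad\quad \varphi_v=\beta\cdot(\eta h_v+s^2\pi_v,\ \eta h_v')\quad(r=1).$$
Property (a) is immediate.

For (b), work first on $[\frac18,\frac78]$. Near a tangency, the first coordinate of the difference is at least $s^{r+1}$, so $\rho\ge s=s\|v-w\|$. Elsewhere, some coordinate that enters $\rho$ with exponent $1/2$ or $1/3$ differs by at least $4R^2s^2$. This gives $\rho\ge2Rs$ when $2Rs\le1$. On the rest of $(0,1)$, the $\varphi_v$ are $\beta$ times distinct constants.

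For (c), at a tangency the $x_0$ coordinates differ by $s^{r+1}$, the $x_r$ coordinates differ by $O(s^2)$, and any remaining coordinate agrees. ∎

### 4.2 The iteration

Put $\sigma=s/(10C_0)$ and $\lambda=n/(30C_0^2)$. Fix $s\le1$ so small that Lemma 5 holds and
$$4\sigma R\le1,\qquad C_*s^2\le1,\qquad 2C_*s^3+C_*^2s^4\le\sigma^2.\tag{9}$$
For an interval $I$, write $E(\psi,I)=|I|^{-1}\int_I|\psi^{(r+1)}|^2$.

**Proposition 6.** *Suppose $k\ge0$, $k\sigma^2\le2B$ and $\|z\|\le3$. Let $\psi$ be smooth on a compact interval $I$, and let $U\subset G$ be an open set containing $\gamma_\psi(\operatorname{int}I)$. There is $g:G\to Z$, compactly supported in $U$, such that $f=tz+g$ is 3-Lipschitz and has the following property.*

*Suppose $F:G\to Y$ is $\lambda$-Lipschitz and $QF-f$ is constant on $U$. Then the difference quotient $a$ of $F\circ\gamma_\psi$ across $I$ satisfies*
$$|a|^2+k\sigma^2\le B+4B\big(|z|^2+E(\psi,I)\big).\tag{10}$$

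*Proof.* On any interval, the formula for the speed gives
$$|a|^2\le B(1+E(\psi,I)).\tag{11}$$
So $g=0$ works for $k=0$. Let $k\ge1$, and assume the proposition for $k-1$.

*Step 1: reduction to short intervals.* Remove two end pieces from $I$, of total length $|I|/(k+1)$. Divide the rest into intervals of a small length $\delta$, on each of which $\psi^{(r+1)}$ oscillates by at most $s$.

For each short interval $I_0=[t_0,t_0+\delta]$, we will construct a perturbation that forces (10) on $I_0$ with $k+1$ in place of $k$. Its support will be compact and contained in the slab $\{t\in\operatorname{int}I_0\}$. We then add these perturbations. On the end pieces, (11) gives (10) with $0$ in place of $k$. Averaging over all pieces and using convexity of $|a|^2$ then gives (10) on $I$.

If $|z|^2+E(\psi,I_0)\ge1$, no perturbation is needed, by (11) and $(k+1)\sigma^2\le3B$. So assume that $|z|^2+E(\psi,I_0)<1$. Then $\|z\|\le1$, and $|\psi^{(r+1)}|\le2$ on $I_0$.

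*Step 2: the curves.* Write $\theta=(t-t_0)/\delta$. On $I_0$, put
$$\psi_v(t)=\psi(t)+\delta^{r+1}\varphi_v(\theta),\qquad\gamma_v=\gamma_{\psi_v}.$$
These curves have the same endpoints as $\gamma_\psi|_{I_0}$ and are otherwise disjoint. Their speed is at most $4$. Since $\varphi_v^{(r+1)}$ has mean zero, (9) gives
$$E(\psi_v,I_0)\le E(\psi,I_0)+\sigma^2.\tag{12}$$

Let $K_v$ be the part of $\gamma_v$ with $\theta\in[\frac18,\frac78]$. The coordinate $t$ is 1-Lipschitz, so the speed bound gives
$$d(\gamma_v(t),\gamma_w(t))\le5\,d(\gamma_v(t),\gamma_w(t')).$$
By (8) and Lemma 5(b), it follows that $d(K_v,K_w)\ge2\delta\sigma\|v-w\|$.

*Step 3: the perturbation.* Define $g^0=\delta\sigma v$ on the $\delta\sigma/2$-neighbourhood of $K_v$. Put $g^0=0$ at distance at least $\delta$ from all these neighbourhoods. This map is 1-Lipschitz. Extend it to $G$ with $\|g^0\|\le\delta\sigma R$, and put $g_0=\chi(\theta)g^0$. Then $\operatorname{Lip}g_0\le2$, so $tz+g_0$ is 3-Lipschitz.

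The curves $\gamma_v$ and the support of $g_0$ lie within $O(\delta)$ of $\gamma_\psi(I_0)$. Because the end pieces of $I$ were removed, we can choose $\delta$ so that they lie in $U$ for every $I_0$.

Subdivide $I_0$ into intervals $I^i$. As nodes, use the points corresponding to the breakpoints of $\chi$, the endpoints of $J$, and all meeting times. The open arcs $\gamma_v(\operatorname{int}I^i)$ have pairwise disjoint open neighbourhoods
$$U_{v,i}\subset U\cap\{t\in\operatorname{int}I^i\}$$
on which $g_0=\delta\sigma\chi(\theta)v$. On $U_{v,i}$, the map $tz+g_0$ equals $tz_{v,i}$ plus a constant, where $z_{v,i}=z+\sigma\chi'v$ has norm at most $2$.

Apply the induction hypothesis to $\psi_v$, $I^i$, $U_{v,i}$ and $z_{v,i}$, obtaining $g_{v,i}$. The perturbation for $I_0$ is
$$g_0+\sum_{v,i}g_{v,i}.$$
The resulting $f$ is locally 3-Lipschitz. Since $G$ is geodesic, it is 3-Lipschitz.

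*Step 4: the energy gain.* Let $F$ be as in the statement. Let $a_0$ be its difference quotient across $I_0$. At the nodes, define
$$u_v(\theta)=\frac{F(\gamma_v(t_0+\delta\theta))-F(\gamma_\psi(t_0))}{\delta}-\theta a_0,$$
and interpolate linearly. All the $g_{v,i}$ vanish at the heights of the nodes. Hence $Qa_0=z$ and $Qu_v=\sigma\chi v$. At the meeting time of an edge,
$$\|u_v-u_w\|\le\lambda C_0s=n\sigma/3.$$
So Lemma 3 applies, with $\sigma$ in place of $s$.

Average the inequalities given by the induction hypothesis, with weights $|I^i|/(\delta N)$. Both $u_v'$ and $\chi'$ have mean zero. Using (12), we obtain
$$|a_0|^2+\frac{\sigma^2}{N\ell}+(k-1)\sigma^2\le B+4B\big(|z|^2+16nR^2\sigma^2+E(\psi,I_0)+\sigma^2\big).$$
Since $1/(N\ell)\ge64BnR^2+4B+2$, this is (10) on $I_0$ with $k+1$ in place of $k$. ∎

Take $\psi=0$, $z=0$, $U=G$ and $B<k\sigma^2\le2B$. Then (10) is impossible, so $f$ has no $\lambda$-Lipschitz lift. Both model groups therefore satisfy $\lambda_n(G)\ge n/(90C_0^2)$.

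### 4.3 General Carnot groups

Now let $G$ be a Carnot group with Lie algebra $V_1\oplus V_2\oplus\cdots$ and $\dim[G,G]\ge2$.

**Lemma 7.** *There is a Carnot subgroup $H$, generated by a subspace of $V_1$, and a graded normal subgroup $K\subset[H,H]$ of $H$, such that $H/K$ is one of the two model groups.*

*Proof.* Suppose first that $V_3\ne0$. Then $[\mathsf x,[\mathsf x,\mathsf y]]\ne0$ for some $\mathsf x,\mathsf y\in V_1$. Otherwise the triple bracket on $V_1$ would be alternating, and the Jacobi identity would make it zero.

Take the subalgebra generated by $\mathsf x,\mathsf y$. Factor out its layers above the third, and a complement of $[\mathsf x,[\mathsf x,\mathsf y]]$ in the third. After subtracting a multiple of $\mathsf x$ from $\mathsf y$, we have $[\mathsf y,[\mathsf x,\mathsf y]]=0$. This is the Engel algebra.

Now suppose that $V_3=0$, so $\dim V_2\ge2$. We claim that $\dim[\mathsf x,V_1]\ge2$ for some $\mathsf x\in V_1$. Suppose not, and choose independent brackets $[\mathsf x,\mathsf y]$ and $[\mathsf x',\mathsf y']$. A bracket of one of $\mathsf x,\mathsf y$ with one of $\mathsf x',\mathsf y'$ lies on both lines they span, so it vanishes. But then $\dim[\mathsf x+\mathsf x',V_1]\ge2$, a contradiction.

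Choose $\mathsf x,\mathsf y_1,\mathsf y_2$ with $\mathsf z_i=[\mathsf x,\mathsf y_i]$ independent, and take the subalgebra they generate. Factor out a complement of $\operatorname{span}(\mathsf z_1,\mathsf z_2)$ in its second layer. Then $[\mathsf y_1,\mathsf y_2]=c_1\mathsf z_1+c_2\mathsf z_2$ for some $c_1,c_2$. The vectors $\mathsf y_1-c_2\mathsf x$ and $\mathsf y_2+c_1\mathsf x$ commute, and we obtain the five-dimensional model. ∎

Homogeneous left-invariant metrics on a Carnot group are bi-Lipschitz equivalent. Hence $\lambda_n(H)\le C_G\lambda_n(G)$. It remains to show that $\lambda_n(H/K)\le\lambda_n(H)$ for the quotient metric.

Let $f:H/K\to Z$ be Lipschitz and zero at the identity. Let $F$ be a Lipschitz lift of its pullback to $H$. The nilpotent group $K$ has a right-invariant mean $\mathcal M$. Put
$$\bar F(x)=\mathcal M_{k\in K}\big(F(kx)-F(k)\big).$$
The averaged function is bounded, by left invariance of the metric. The map $\bar F$ is again a lift, with $\operatorname{Lip}\bar F\le\operatorname{Lip}F$. It satisfies $\bar F(kx)=\bar F(k)+\bar F(x)$ for $k\in K$.

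In particular, $\bar F(k^j)=j\bar F(k)$. Since $k\in[H,H]$, we have $d(1,k^j)=O(\sqrt j)$, and so $\bar F(k)=0$. Thus $\bar F$ descends to $H/K$. Lemma 1 now gives (2) for $G$, which proves Theorem A(1).

### 4.4 Discrete groups

Let $\Gamma$ be a finitely generated nilpotent group. By Pansu's theorem [P], its rescaled word metrics converge in the pointed Gromov–Hausdorff sense to a Carnot group $G$. The dimensions of the layers of $G$ are the ranks of the lower central quotients of $\Gamma$.

If $[\Gamma,\Gamma]$ is not virtually cyclic, then $\dim[G,G]\ge2$. Finite subsets of $G$ embed in $\Gamma$ with distortion arbitrarily close to $1$, so $\lambda_n(\Gamma)\ge\lambda_n(G)$. This proves Theorem A(2). ∎

## 5. The upper bound in Theorem B

From now on, $Z$ carries its Euclidean norm, and $\|\cdot\|_p$ denotes the norm of $L_p(\Omega)$. We use the following criterion.

> If, for every $n$, each 1-Lipschitz $f:X\to(Z,|\cdot|)$ has a $\lambda$-Lipschitz lift into $(Y,\|\cdot\|_\infty)$, then $C_2(X)\le\lambda$.

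This follows from (3). Take $f_i$ to be a norming function for $\mu_i$, multiplied by $\|\mu_i\|/(\sum_j\|\mu_j\|^2)^{1/2}$.

Normalize the least nonzero distance in $X$ to be $1$, and put $K=1+\lceil\log_2\Delta\rceil$. For $0\le j\le K$, let $X_j$ be a maximal subset with pairwise distances at least $2^j$. Thus $X_0=X$. Choose $p_j(x)\in X_j$ with $d(x,p_j(x))<2^j$.

Let $f$ be 1-Lipschitz, and put $u_\varepsilon=\langle\varepsilon,f\rangle$. Fix $T\ge1$. Call $x$ *good for $\varepsilon$* if, for every $1\le j\le K$, the function $u_\varepsilon$ is $T$-Lipschitz on
$$(X_{j-1}\cup X_j)\cap B(x,2^{j+1}).$$
Each of these sets has at most $2D^4$ points. By Hoeffding's inequality,
$$\mathbb P(x\text{ is not good})\le\pi:=8KD^8e^{-T^2/2}.$$

Let $x\ne y$ be good, and take the least $j\ge1$ with $d(x,y)\le2^j$. The chain
$$x=p_0(x),\dots,p_j(x),\ p_j(y),\dots,p_0(y)=y$$
has length at most $9\cdot2^j\le18\,d(x,y)$. Each step lies in one of the sets tested for $x$ or $y$. So $u_\varepsilon$ is $18T$-Lipschitz on the good points. Let $F_\varepsilon$ be an $18T$-Lipschitz function on $X$ that agrees with it there.

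For fixed $x,y$, the random variable
$$\xi=(u_\varepsilon-F_\varepsilon)(x)-(u_\varepsilon-F_\varepsilon)(y)$$
vanishes with probability at least $1-2\pi$. It also satisfies $\|\xi\|_4\le20T\,d(x,y)$. Take $T=C\sqrt{\log(KD)}$ with $C$ a large absolute constant. Then
$$|Q\xi|\le\|\xi\|_2\le20T(2\pi)^{1/4}d(x,y)\le\tfrac12d(x,y).$$
Thus $f-QF$ is $\frac12$-Lipschitz. Repeat the construction on this remainder and sum the geometric series, working modulo constants. This gives a $36T$-Lipschitz lift of $f$ and completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

Here $c$ and $C$ denote positive absolute constants.

Let $S\subset\Omega$ have probability at least $15/16$. Khintchine's inequality and Cauchy–Schwarz give
$$\mathbb E\,|\langle\varepsilon,x\rangle|1_S\ge(3^{-1/2}-\tfrac14)|x|\ge|x|/4.$$
By duality,
$$\text{every }h\in Z\text{ has a lift }H\text{ supported in }S\text{ with }\|H\|_\infty\le4|h|.\tag{13}$$

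Fix a smoothed maximum $\Theta$ on $[0,\infty)^2$. We require it to be convex, 1-homogeneous, nondecreasing in each variable, and $C^2$ off the origin. We also require $\Theta(p,q)=\max(p,q)$ unless $\frac12<p/q<2$. Define a norm on $Y$ by
$$\mathcal N(a)=\Theta(\|a\|_\infty,\,32\|a\|_2).$$
Then $\|a\|_\infty\le\mathcal N(a)\le33\|a\|_\infty$.

This norm is smooth in enough directions. Given $a\ne0$, put $p=\|a\|_\infty$, $q=32\|a\|_2$ and $S=\{\varepsilon:|a(\varepsilon)|\le q/8\}$. Then $\mathbb P(S)\ge15/16$. If $H$ is supported in $S$ and $\|H\|_\infty\le c\,\mathcal N(a)$, then
$$\mathcal N(a+H)=\Theta(p,\,32\|a+H\|_2).$$
Indeed, if $p\ge q/4$, the supremum norm is unchanged. If $p<q/4$, both sides equal $32\|a+H\|_2$.

The function $b\mapsto\Theta(p,32\|b\|_2)$ is constant where $32\|b\|_2\le p/2$. Near $a$ in $L_2$, it therefore has gradient $O(1)$ and Hessian $O(1/\mathcal N(a))$. So there is a linear functional $\phi$, with $|\phi(H)|\le C\|H\|_\infty$, such that
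$$\mathcal N(a+H)\le\mathcal N(a)+\phi(H)+C\frac{\|H\|_\infty^2}{\mathcal N(a)}\qquad(\operatorname{supp}H\subset S).\tag{14}$$
For $\|H\|_\infty>c\,\mathcal N(a)$, this inequality follows from the triangle inequality.

**Lemma 8.** *There is an absolute $\lambda$ with the following property. If $Qa=z$, $\mathcal N(a)\le\lambda|z|$ and $h\perp z$, then there is $H$ with $QH=h$ and*
$$\mathcal N(\alpha a+H)\le\lambda|\alpha z+h|\qquad(\alpha\in\mathbb R).$$

*Proof.* Take $\lambda$ large. If $\mathcal N(a)\le\lambda|z|/2$, any lift from (13) works. Otherwise, scale so that $|z|=1$. Take lifts $H_h$ and $H_z$ of $h$ and $z$ from (13), supported in the set $S$ above. Put
$$\tau=\frac{\phi(H_h)}{\mathcal N(a)-\phi(H_z)},\qquad H_0=H_h+\tau H_z,\qquad H=H_0-\tau a.$$
Then $QH=h$ and $\phi(H_0)=\tau\mathcal N(a)$. Also $|\tau|\le C|h|/\lambda\le|h|/2$, and both $\mathcal N(H)$ and $\mathcal N(H_0)$ are at most $C|h|$.

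If $|\alpha|\le|h|$, then
$$\mathcal N(\alpha a+H)\le\lambda|\alpha|+C|h|\le\lambda\sqrt{\alpha^2+|h|^2}.$$
If $\alpha>|h|$, apply (14) and homogeneity to $(\alpha-\tau)a+H_0$. The terms containing $\tau\mathcal N(a)$ cancel, leaving
$$\mathcal N(\alpha a+H)\le\lambda\alpha+C|h|^2/\alpha\le\lambda\sqrt{\alpha^2+|h|^2}.$$
The case $\alpha<-|h|$ follows by changing the signs of $h$ and $H_h$. ∎

A graph of treewidth at most two is a spanning subgraph of a 2-tree. A 2-tree is built from one edge by repeatedly joining a new vertex to both ends of an existing edge. Given $f:X\to Z$, we construct a lift in this order, maintaining
$$\mathcal N(F(x)-F(y))\le\lambda|f(x)-f(y)|$$
on every edge of the 2-tree.

For the first edge, use (13). Suppose $w$ is joined to the edge $xy$. Put $z=f(y)-f(x)$ and $a=F(y)-F(x)$. Write $f(w)-f(x)=\alpha z+h$ with $h\perp z$. Take $H$ from Lemma 8 and set $F(w)=F(x)+\alpha a+H$. The lemma, applied with $\alpha$ and with $\alpha-1$, gives the inequality on both new edges.

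If $f$ is 1-Lipschitz for the graph metric, then $F$ is $\lambda$-Lipschitz. By the criterion in Section 5, $C_2(X)\le\lambda$. ∎

## 7. What remains open

The proof of Theorem A needs the energy spent bending the curves to be much smaller than the energy forced on the lift. In Section 4 these have orders $s^4$ and $s^2$. In Euclidean space the same construction makes both of order $s^2$. A Heisenberg group has only one commutator direction, whereas Lemma 5 uses two. I do not know whether $P_1(X)$ is universal in these remaining cases. By Theorem B, a linear copy of $\ell_\infty^k$ with bounded distortion in their transportation cost spaces would need a support whose aspect ratio is at least doubly exponential in $k$.
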